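\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Mob}{\mathsf{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

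\title[Uniqueness of tangent cones]{Uniqueness of tangent cones for semilinear free boundary problems with a topological constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Novack, Restrepo and Skorobogatova proved that minimizers of capacity and Allen--Cahn energies under a homotopic spanning constraint have free boundaries that are analytic outside a set of codimension two, and they described the singular points in the plane. We prove that in $\R^3$ a minimizer has a unique blow-up, and its free boundary has a unique tangent cone, at every point. The possible orders of vanishing form a discrete set. In higher dimensions the same holds outside a set of codimension four. The results also apply to energy-minimizing maps into star-shaped trees, for which uniqueness was known at triple and tetrahedral junctions. The proof rests on a gradient inequality of \L ojasiewicz type. We obtain it by showing that the energy of two-valued solutions on the sphere is an o-minimal function of the branch points, even when these collide.
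\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\mathbf W\subset\R^{n+1}$ be compact and let $\Omega=\R^{n+1}\setminus\mathbf W$. A \emph{spanning class} is a family $\mathcal C$ of smooth embedded loops, none of them contractible in $\Omega$, that contains every smooth embedded loop homotopic in $\Omega$ to one of its members. Following \cite{HP}, a set is \emph{$\mathcal C$-spanning} if it meets every loop of $\mathcal C$. We consider minimizers of
\begin{equation}\label{eq:problem}
\mathcal E(u)=\int_\Omega|\nabla u|^2+F(u)\quad\text{among }u\in (C^0\cap W^{1,2}_\loc)(\Omega;[0,1])\text{ with $\{u=1\}$ $\mathcal C$-spanning},
\end{equation}
under one of the two side conditions
\begin{equation}\label{eq:side}
u\to0\text{ at infinity}\qquad\text{or}\qquad\int_\Omega V(u)=1.
\end{equation}
The first condition, with $F=0$, leads to surfaces of least capacity. The second gives the diffuse soap film model of Maggi, Novack and Restrepo \cite{MNR}.

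Novack, Restrepo and Skorobogatova \cite[Theorem 1.1]{NRS} proved that minimizers are locally Lipschitz. They also proved that, in each component of $\Omega$ where $u\not\equiv1$, the free boundary $\{u=1\}$ is the union of an analytic hypersurface $\Rcal$ and a closed set $\Scal$ of Hausdorff dimension at most $n-1$. For $n=1$ they showed that finitely many curves meet with equal angles at each point of $\Scal$. For $n\ge2$ their theorem does not describe the free boundary at points of $\Scal$, and \cite[Remark 1.6]{NRS} asks for such a description in $\R^3$.

To formulate the question, put $v=1-u$ and define the height, the frequency and the rescalings
\begin{equation}\label{eq:rescale}
H_x(r)=\frac1{r^n}\int_{\pa B_r(x)}v^2,\qquad N_x(r)=\frac{r^{1-n}}{H_x(r)}\int_{B_r(x)}|\nabla v|^2,\qquad v_{x,r}=\frac{v(x+r\,\cdot)}{H_x(r)^{1/2}}.
\end{equation}
Subsequential limits of $v_{x,r}$ as $r\to0$ are called \emph{tangent functions}. They are homogeneous of degree $N_x(0^+)$. The basic problem is whether they depend on the subsequence.

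\subsection{Main results}
We keep the hypotheses of \cite[Theorem 1.1]{NRS}: $F,V\in C^2([0,1];[0,\infty))$ vanish at $0$, their derivatives vanish at $0$ and $1$, and $V$ is strictly increasing. An \emph{equiangular network} is a subset of $\Sp$ made of finitely many closed curves and arcs, analytic and disjoint away from finitely many vertices, such that the arcs end at vertices and at least three of them meet, with equal angles, at each vertex.

\begin{theorem}[Uniqueness of tangent cones]\label{thm:main}
There is a universal set $\Acal\subset[1,\infty)$, with finitely many elements in each bounded interval, for which the following holds. Let $n\ge2$, let $u$ be a minimizer of \eqref{eq:problem}--\eqref{eq:side}, let $\Omega'$ be a component of $\Omega$ on which $u\not\equiv1$, and let $\Gamma=\Omega'\cap\{u=1\}=\Rcal\sqcup\Scal$. Then there is a set $\Sigma\subset\Scal$ with
\[
\Sigma=\varnothing\quad\text{if }n=2,\qquad\dim_{\mathcal H}\Sigma\le n-3\quad\text{if }n\ge3,
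\]
and with the following properties.

\smallskip\noindent{\bf (i):} For every $x\in\Gamma\setminus\Sigma$, the rescalings $v_{x,r}$ converge as $r\to0$, locally uniformly and in $W^{1,2}_\loc$, to a function $\varphi_x$. The sets $(\Gamma-x)/r$ converge to $\{\varphi_x=0\}$ locally in the Hausdorff sense.

\smallskip\noindent{\bf (ii):} The degree of $\varphi_x$ belongs to $\Acal$. Up to a rotation, $\{\varphi_x=0\}$ is the product of $\R^{n-2}$ with the cone over an equiangular network.

\smallskip\noindent{\bf (iii):} $\Scal\setminus\Sigma=\Scal_{n-1}\sqcup\Scal_{n-2}$, where $\Scal_j$ is covered by countably many $j$-dimensional Lipschitz graphs. At each point of $\Scal_{n-1}$ the tangent cone consists of three or more half-hyperplanes meeting with equal angles.
\end{theorem}

The proof also covers the model problem of optimal partition theory. Let $\T_q\subset\R^q$ be the union of the non-negative coordinate half-axes.

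\begin{theorem}[Harmonic maps into stars]\label{thm:trees}
Let $n\ge2$ and let $U\not\equiv0$ be a locally energy-minimizing map from a connected open subset of $\R^{n+1}$ into $\T_q$. Then the conclusions of Theorem \ref{thm:main} hold for $v=|U|$ and $\Gamma=\{U=0\}$, and the maps $U(x+r\,\cdot)/H_x(r)^{1/2}$ converge for every $x\in\Gamma\setminus\Sigma$. In particular, in $\R^3$ tangent maps are unique at every point of $\Gamma$, and the admissible frequencies form a discrete set.
\end{theorem}

\subsection{Discussion}

\subsubsection{Commentary on the proofs and plan of the article}
Sections \ref{s:seg}--\ref{s:unique} treat a class of weak solutions in which the components of $\{v>0\}$ carry labels, so that $v$ is the modulus of a map into a tree. The spanning constraint enters only in Section \ref{s:min}, where we show that minimizers belong to this class.

We aim at a gradient inequality for the energy on $\Sp$, as in Simon's method \cite{Si83}. His theorem does not apply, because the vertices of the nodal network move and a vertex of order four or more can split. We proceed in three steps.

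First, changing the sign of a solution across each nodal arc produces a section of a flat line bundle, branched at the vertices of odd order. For fixed branch points the problem is linear. In Section \ref{s:KL} we prove that its least energy, as a function of the branch points, is definable in the o-minimal structure $\R_{\rm an,exp}$. Kurdyka's theorem \cite{Ku} then gives a gradient inequality that is uniform up to collisions.

Second, in Section \ref{s:comp} we compare an almost homogeneous solution with an exactly homogeneous map that solves the equation up to a finite-dimensional error. The distance between the two maps is almost subharmonic. This gives linear estimates without any knowledge of the singular set.

Third, when $n\ge3$ the resulting inequality is useful only at scales where the points of a given frequency spread in $n-2$ directions. In Section \ref{s:unique} we show that a set of dimension greater than $n-3$ supplies a positive proportion of such scales. Since the frequency is monotone, a positive proportion is enough.

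\subsubsection{Further remarks}

\begin{remark}[Earlier results]
For harmonic maps into trees and segregation problems, the bound $\dim_{\mathcal H}\Scal\le n-1$ goes back to \cite{GS,CL08,TT}. Alper \cite{Al} and Dees \cite{De} proved that the singular set is rectifiable, and Breiner and Dees \cite{BD} proved the same for its strata. So the rectifiability in part (iii) is new only for the semilinear problem.

Uniqueness of the tangent map was proved at triple junctions by Ognibene and Velichkov \cite{OV} (see also \cite{DSS1}), and at tetrahedral junctions by De Silva, Savin and Shahgholian \cite{DSS2}. These are the closest results to ours. They also give $C^{1,\alpha}$ regularity near those two cones, in every dimension, by classifying the relevant solutions of the linearized equation. An earlier uniqueness argument in \cite{CL10} has a gap, as explained in \cite{OV}. To our knowledge, neither uniqueness at general singular points nor discreteness of the frequencies was known in $\R^3$, even in the setting of Theorem \ref{thm:trees}. For the different class of Dirichlet-minimizing multi-valued functions, Krummel and Wickramasekera \cite{KW} proved uniqueness at $\mathcal H^{n-1}$-almost every branch point.
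\end{remark}

\begin{remark}[Ideas taken from elsewhere]
The link between nodal partitions and critical positions of branch points appears in the work of Noris and Terracini \cite{NT} and, on the sphere, of Taubes and Wu \cite{TW}. Leading-order asymptotics for colliding branch points are obtained in \cite{FNOS}. Subharmonicity of the distance between harmonic maps into a tree is classical \cite{GS}, and it is used to control the solution near junctions in \cite{DSS1,DSS2}. Applying a \L ojasiewicz inequality on cross-sections, with errors controlled at nearby singular points, is an idea of Simon \cite{Si95}. Lemma \ref{l:cubes} is a variant of known results on the local distribution of measures; see \cite{SSS}.
\end{remark}

\begin{remark}[What is not proved]
We do not know whether tangent functions are unique at every point when $n\ge3$. The singular set of a link in $\mathbb S^3$ is no longer described by finitely many parameters, so Section \ref{s:KL} has no evident analogue there. We also obtain no explicit rate of convergence and no parametrization of $\Gamma$ by its tangent cone.
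\end{remark}

\subsection{Notation}
Throughout, $n\ge2$. Points of $\R^{n+1}$ are written $X=(\rho\omega,y)$ with $\rho\ge0$, $\omega\in\Sp$ and $y\in\R^{n-2}$. Given a degree $\alpha$, we put $\lambda=\alpha(\alpha+1)$ and
\[
e(A,B)=\nabla_\omega A\cdot\nabla_\omega B-\lambda AB,\qquad E(w)=\int_{\Sp}e(w,w).
\]
For $W$ defined on $\Sp$ we write $\bar W=\rho^\alpha W(\omega)$, regarded as defined on $\R^3$ or on $\R^{n+1}$. Differential inequalities are meant in the sense of distributions.

A \emph{gauge} is a non-decreasing function $\psi:(0,\infty)\to(0,1]$ with $\int_0^1ds/\psi(s)<\infty$. The minimum of finitely many gauges is a gauge. Every gauge satisfies
\begin{equation}\label{eq:gauge}
\frac{s}{\psi(s)}\le\int_0^s\frac{dt}{\psi(t)}\to0\qquad\text{as }s\to0.
\end{equation}

\section{Segregated solutions and their blow-ups}\label{s:seg}

\subsection{Stationary solutions}
Let $G\in C^2([0,1])$ satisfy $G(0)=G'(0)=G'(1)=0$, and put $k_G=\frac12\sup|G''|$. A \emph{stationary solution} in a connected open set is a locally Lipschitz function $v\not\equiv0$ with values in $[0,1]$ such that $2\Delta v\ge G'(v)$, with equality in $\{v>0\}$, and
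\begin{equation}\label{eq:inner}
\int\big(|\nabla v|^2+G(v)\big)\operatorname{div}T-2\nabla v\cdot DT\,\nabla v=0
\end{equation}
for every smooth compactly supported vector field $T$. When $G=0$ we drop the bound $v\le1$.

We use the following facts from \cite[Sections 2--4]{NRS}; see also \cite{TT}. The lower frequency bound assumed in \cite{NRS} is automatic for Lipschitz solutions \cite[Remark 1.5]{NRS}.

\smallskip\noindent{\bf (P1)} Put $\tilde N_x(r)=rH_x'(r)/(2H_x(r))=\int_{\pa B_1}v_{x,r}\,X\cdot\nabla v_{x,r}$, so that $r\pa_rv_{x,r}=X\cdot\nabla v_{x,r}-\tilde N_x(r)v_{x,r}$. For small $r$, locally uniformly in $x\in\{v=0\}$,
\[
N_x(r)\le C,\qquad\tilde N_x(r)=N_x(r)+O(r^2),\qquad rN_x'(r)\ge2\|r\pa_rv_{x,r}\|^2_{L^2(\pa B_1)}-Cr^2.
\]
The last inequality is the computation in \cite[Lemma 2.9]{NRS}, with the Cauchy--Schwarz deficit retained.

\smallskip\noindent{\bf (P2)} If $x_k$ stays in a compact subset of $\{v=0\}$ and $r_k\to0$, then the $v_{x_k,r_k}$ are locally equi-Lipschitz. A subsequence converges, locally uniformly and in $W^{1,2}_\loc$, to an entire stationary solution with $G=0$. The same holds for a sequence of homogeneous solutions with $G=0$, bounded degrees and unit norm in $L^2(\pa B_1)$. Under these convergences the frequency $N_x(0^+)$ is jointly upper semicontinuous in the point and the function. A homogeneous solution of degree $\alpha$ has frequency at most $\alpha$ everywhere. Equality holds exactly on its \emph{spine}, the subspace of directions along which it is invariant.

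\smallskip\noindent{\bf (P3)} The zero set is $\Rcal\sqcup\Scal$. The frequency is $1$ on $\Rcal$ and at least $3/2$ on $\Scal$, and $\Scal$ is closed with $\dim_{\mathcal H}\Scal\le n-1$. Near a point of $\Rcal$ the zero set is an analytic hypersurface and $v=|\tilde v|$, where $\tilde v\in C^2$, $\nabla\tilde v\ne0$ and $|\Delta\tilde v|\le k_Gv$. In the plane, the homogeneous solutions of positive degree with $G=0$ are rotations of $c|\operatorname{Re}z^{k/2}|$ with $k\ge2$ an integer.

\subsection{Labels and cones}
Let $\T=\{t\mathbf e_i:t\ge0,\ i\in\mathbb N\}\subset\ell^1$, so that $\T_q\subset\T$. We write $|\cdot|$ for the $\ell^1$ norm and call $i$ the \emph{label} of $t\mathbf e_i$ when $t>0$. For $U\in\T$ put $\hat U_i=2U_i-|U|$. Then
\begin{equation}\label{eq:dist}
|U-t\mathbf e_i|=|\hat U_i-t|\qquad\text{for all }t\ge0.
\end{equation}
On a convex set, a continuous map $U$ into $\T$ has the same Lipschitz constant as $|U|$.

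\begin{definition}[Segregated solutions and cones]
A \emph{segregated solution} is a continuous map $U$ into $\T$ such that $v=|U|$ is a stationary solution and $\Delta\hat U_i\le k_Gv$ for every $i$. We call $U$ \emph{harmonic} if $G=0$. A \emph{cone of degree $\alpha\ge1$} is a map $\Phi:\Sp\to\T$ such that $\bar\Phi$ is harmonic in $\R^3$. We let $\Acal$ be the set of degrees of cones.
\end{definition}

A locally energy-minimizing map $U\not\equiv0$ into $\T_q$ is harmonic in this sense. Indeed, it is locally Lipschitz, each $U_i$ is subharmonic and each $\hat U_i$ is superharmonic \cite{GS,CTV}, while \eqref{eq:inner} follows from minimality. We write $U_{x,r}=U(x+r\,\cdot)/H_x(r)^{1/2}$.

The goal of Sections \ref{s:seg}--\ref{s:unique} is the following statement.

\begin{theorem}[Uniqueness for segregated solutions]\label{thm:seg}
The set $\Acal$ has finitely many elements in each bounded interval. If $U$ is a segregated solution, then the conclusions of Theorem \ref{thm:main} hold for $v=|U|$ and $\Gamma=\{v=0\}$.
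\end{theorem}

\begin{lemma}[Nodal networks]\label{l:network}
Let $O\subset\Sp$ be a union of $M\ge0$ disjoint closed discs. Let $w\ge0$ be continuous on $\Sp$ and positive on $O$. Suppose that $\bar w$ is a stationary solution with $G=0$ in the open cone over $\Sp\setminus O$. Then $\{w=0\}$ is an equiangular network. The number of its vertices and the number of components of $\{w>0\}$ are bounded in terms of $M$ and an upper bound for $\alpha$.
\end{lemma}

\begin{proof}
Let $p\in\Sp$ be a singular point. By homogeneity, every tangent function of $\bar w$ at $p$ is invariant in the direction $p$. By (P3) its singular set is therefore the line $\R p$. If singular points $p_k\in\Sp\setminus\{p\}$ converged to $p$, blowing up at the scales $|p_k-p|$ would give, by (P2), a singular unit vector orthogonal to $p$. Hence there are finitely many singular points.

On a punctured disc around $p$, the local functions $\pm\tilde w$ given by (P3) form a bounded solution of $\Delta\tilde w+\lambda\tilde w=0$, which is either single-valued or changes sign around $p$. Separation of variables in polar coordinates $(t,\theta)$ gives
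\[
\tilde w=c\,t^{k/2}\cos\big(k(\theta-\theta_0)/2\big)+O(t^{k/2+1}),\qquad c\ne0,
\]
and this expansion can be differentiated. Here $k/2$ is the frequency at $p$, so $k\ge3$. Thus exactly $k$ arcs meet at $p$, with equal angles.

A component of $\{w>0\}$ either contains one of the $M$ discs or has first Dirichlet eigenvalue $\lambda$. In the second case its area is bounded below by the Faber--Krahn inequality. This bounds the number of components. Since every vertex has order at least three, Euler's formula shows that there are at most twice as many vertices as components.
\end{proof}

\begin{lemma}[Compactness with labels]\label{l:compact}
For every $\bar\alpha$ there is $q$ with the following properties.

\smallskip\noindent{\bf (i):} Every cone of degree at most $\bar\alpha$ takes values in $\T_q$ after a permutation of the labels. The pairs $(\alpha,\Phi)$, where $\Phi$ is a cone into $\T_q$ of degree $\alpha\le\bar\alpha$ with $\int_{\Sp}|\Phi|^2=1$, form a compact subset of $\R\times C^0(\Sp;\T_q)$.

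\smallskip\noindent{\bf (ii):} Let $U$ be a segregated solution, let $x_k,r_k$ be as in (P2), and let $U^k$ be $U_{x_k,r_k}$ composed with a rotation. Suppose that $|U^k|\to\rho^\alpha w(\omega)$ in $B_3$, with $1\le\alpha\le\bar\alpha$. Then, along a subsequence and after permuting the labels of each $U^k$, we have $U^k\to\bar\Phi$ uniformly in $B_3$ for a cone $\Phi$ into $\T_q$ with $|\Phi|=w$.
\end{lemma}

\begin{proof}
Let $q$ be the bound on the number of components in Lemma \ref{l:network} with $M=0$. Part (i) follows from (P2) and the Arzel\`a--Ascoli theorem, since superharmonicity passes to uniform limits.

In (ii), $\bar w$ is stationary in $B_3$ and independent of $y$. Testing with products and using homogeneity, we see that it is stationary in $\R^3$. So $B_3\cap\{\bar w>0\}$ has at most $q$ components. Choose a point in each. After permuting labels and passing to a subsequence, the labels of $U^k$ at these points lie in $\{1,\dots,q\}$ and do not depend on $k$. Label the components of $\{w>0\}$ accordingly to define $\Phi$. Labels are constant on connected subsets of $\{|U^k|>0\}$, so $U^k\to\bar\Phi$ pointwise, and hence uniformly. The inequalities $\Delta\hat U^k_i\le Cr_k^2$ pass to the limit.
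\end{proof}

\section{A gradient inequality for two-valued functions on the sphere}\label{s:KL}

\subsection{Statement of the inequality}
Fix $\alpha\ge1$ and put $\Lambda=2(\lambda+1)$. Given disjoint closed geodesic discs $Q_1,\dots,Q_M\subset\Sp$, we write
\[
O=\bigcup_jQ_j,\qquad\chi_j=|Q_j|^{-1/2}\mathbf 1_{Q_j},\qquad\pi(g)=\Big(\int_{\Sp}g\chi_j\Big)_{j}\in\R^M.
\]
Note that $|\pi(g)|\le\|g\|_{L^2}$. We call the family of discs \emph{coercive} if
\begin{equation}\label{eq:coercive}
E(|g|)+\Lambda|\pi(g)|^2\ge\frac12\int_{\Sp}\big|\nabla|g|\big|^2+\int_{\Sp}g^2
\end{equation}
whenever $|g|\in W^{1,2}(\Sp)$ and $g\in W^{1,2}(Q_j)$ for each $j$.

\begin{lemma}[Coercive families]\label{l:discs}
Every open subset of $\Sp$ of full measure contains a coercive family.
\end{lemma}

\begin{proof}
By Vitali's theorem, choose finitely many disjoint closed discs of radius at most $t$ in the open set, leaving an area at most $t^4$ uncovered. Poincar\'e's inequality gives $\int_{Q_j}g^2\le Ct^2\int_{Q_j}|\nabla g|^2+\pi_j(g)^2$. The H\"older and Sobolev inequalities give $\int_{\Sp\setminus O}g^2\le Ct^2\||g|\|^2_{W^{1,2}}$. For small $t$ these imply $(\lambda+1)\int g^2\le\frac12\int|\nabla|g||^2+\Lambda|\pi(g)|^2$, which is \eqref{eq:coercive}.
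\end{proof}

Fix a coercive family, and use a stereographic coordinate $z$ whose pole lies in $O$. Let $Z=(z_1,\dots,z_m)$ be a tuple of distinct points of $\Sp\setminus O$, with $m$ even. Let $\mathcal I_Z$ be the flat Euclidean line bundle over $\Sp\setminus Z$ with monodromy $-1$ around each $z_i$. Let $W^{1,2}(\mathcal I_Z)$ be the space of sections $h$ with $h,\nabla h\in L^2$. Since points have zero capacity, $|h|\in W^{1,2}(\Sp)$, and sections vanishing near a given finite set are dense.

Choose a flat isometric trivialization of $\mathcal I_Z$ over each $Q_j$, so that $\pi(h)$ is defined. For $a\in\R^M$ put
\[
J_a(h)=E(|h|)+\Lambda|\pi(h)-a|^2,\qquad f(Z,a)=\min_{h\in W^{1,2}(\mathcal I_Z)}J_a(h).
\]
By \eqref{eq:coercive}, $J_a$ is a coercive quadratic functional, so its minimizer is its only critical point. The function $f(Z,\cdot)$ is a quadratic form. Changing the trivialization over $Q_j$ only changes the sign of $a_j$.

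For $Z'$ near $Z$, consider the diffeomorphism
\begin{equation}\label{eq:move}
\Theta_{Z'}=\mathrm{id}+\sum_i\beta_i\,(z_i'-z_i),
\end{equation}
where the cutoff $\beta_i$ has small support and equals $1$ near $z_i$. It identifies $\mathcal I_{Z'}$ with $\mathcal I_Z$, and we use it to transport the trivializations. The pulled-back functional depends analytically on $Z'$, so $f$ is real-analytic near $(Z,a)$. The point of the next theorem is its uniformity as points of $Z$ collide.

\begin{theorem}[Gradient inequality up to collisions]\label{thm:KL}
Let $\mathcal Z\subset\Sp\setminus O$ be compact and let $m_0,R>0$. There is a gauge $\psi$ such that, for every choice of trivializations,
\[
|\nabla f(Z,a)|\ge\psi\big(|f(Z,a)|\big)
\]
whenever $Z$ consists of at most $m_0$ points of $\mathcal Z$, $|a|<R$ and $f(Z,a)\ne0$.
\end{theorem}

\subsection{Tame families}
\emph{Definable} means definable in $\R_{\rm an,exp}$. This is the structure generated by the semialgebraic sets, the exponential, and the restrictions to compact boxes of functions analytic near those boxes. It is o-minimal \cite{DMM}. We use the following result.

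\begin{theorem}[Kurdyka {\cite[Theorem 1]{Ku}}]\label{thm:Ku}
Let $g>0$ be a differentiable definable function on a bounded open subset of a Euclidean space. There are $c,s_0>0$ and a positive, strictly increasing, definable $C^1$ function $\Psi$ on $(0,\infty)$ such that $\Psi'(g)|\nabla g|\ge c$ wherever $g<s_0$.
\end{theorem}

We need a substitute for definability for maps into Banach spaces. Call a map from a definable set into a Banach space \emph{tame} if its domain is a finite union of definable sets on each of which it has the form $\mathsf A\circ p$. Here $p$ is a bounded definable map into a Euclidean space, and $\mathsf A$ is real-analytic on a neighborhood of the closure of the image of $p$. Tame maps have the following properties.

\smallskip\noindent{\bf (T1)} A real-valued map is tame if and only if it is bounded and definable. To see this, cover the closure of the image of $p$ by finitely many boxes.

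\smallskip\noindent{\bf (T2)} Tameness is preserved by precomposition with definable maps, by sums, and by bounded multilinear operations.

\smallskip\noindent{\bf (T3)} Let $\Qcal$ be a tame family of bounded quadratic forms on a Hilbert space, and let $\mathsf p$ be a fixed bounded linear map onto another Hilbert space. If the forms are uniformly coercive on $\ker\mathsf p$, then the family of forms $A\mapsto\min\{\Qcal(h):\mathsf ph=A\}$ is tame.

\smallskip
To prove (T3), split the space as $\ker\mathsf p\oplus(\ker\mathsf p)^\perp$. The minimum is the Schur complement $\Qcal_{22}-\Qcal_{21}\Qcal_{11}^{-1}\Qcal_{12}$. If $\Qcal_{11}=\mathsf A\circ p$, uniform coercivity makes $\mathsf A$ invertible on the closure of the image of $p$, and hence on a neighborhood of it. So $\Qcal_{11}^{-1}$ is tame.

\subsection{The energy of a neck}
For $\kappa\ge0$ and $S\subset\mathbb C$ put
\[
E_\kappa(h;S)=\int_S|\nabla h|^2-\frac{4\lambda\kappa}{(1+\kappa|z|^2)^2}\,h^2,\qquad\Mob_{\kappa,c}(z)=\frac{z+c}{1-\kappa\bar cz}.
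\]
Then $E_1$ is $E$ in the stereographic coordinate, $E_\kappa$ is invariant under $\Mob_{\kappa,c}$, and $E_\kappa(h;tS)=E_{t^2\kappa}(h(t\,\cdot);S)$. Let $\D$ be the unit disc. We take $\kappa_0>0$ so small that, for $\kappa\le\kappa_0$,
\begin{equation}\label{eq:small}
E_\kappa(h;\D)\ge\frac12\int_\D|\nabla h|^2\qquad\text{if }|h|\in W^{1,2}_0(\D).
\end{equation}

Let $\mathbf H_m$ be the space of $W^{1/2,2}$ sections of the flat line bundle over $\pa\D$ with monodromy $(-1)^m$. It has an $L^2$-orthonormal trigonometric basis, with frequencies $\nu\in\frac m2+\mathbb Z$, $\nu\ge0$. For $A\in\mathbf H_m$ we write $A_0$ for the coefficient of the constant mode, which is absent if $m$ is odd, and $A_\perp$ for the sum of the other modes.

For $0<\e\le\frac14$ and $A,B\in\mathbf H_m$, let $\Ncal_{\kappa,\e}(A,B)$ be the least value of $E_\kappa(h;\{\e<|z|<1\})$ among sections with $h=A$ and $h(\e\,\cdot)=B$ on $\pa\D$.

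\begin{lemma}[Necks are tame]\label{l:neck}
If $\kappa_0$ is small, $\Ncal$ is tame on $[0,\kappa_0]\times(0,\frac14]$. If $m$ is even, the terms of $\Ncal$ that couple $A$ and $B$ have the form
\begin{equation}\label{eq:cross}
\gamma A_0B_0+\e\,\mathcal B(A_\perp,B_\perp),
\end{equation}
where $\mathcal B$ is a tame bilinear form and $\gamma$ is definable with $|\gamma|\le C/\log(1/\e)$.
\end{lemma}

\begin{proof}
The form $\Ncal$ is a direct sum over the trigonometric basis. The radial equation for the frequency $\nu$ has the solution $r^\nu\phi_\nu(\kappa r^2)$, where
\[
\phi_\nu(t)={}_2F_1\Big(-\alpha,\alpha+1;\nu+1;\frac t{1+t}\Big).
\]
The hypergeometric coefficients are dominated in modulus by those for $\nu=0$. So there is $t_0>0$, independent of $\nu$, such that $\phi_\nu$ is holomorphic with $|\phi_\nu-1|\le\frac12$ for complex $|t|\le2t_0$. In particular $\phi_\nu^{-2}=\sum_jb_{\nu,j}t^j$ with $b_{\nu,0}=1$ and $|b_{\nu,j}|\le4t_0^{-j}$.

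Write a radial profile as the product of this positive solution and an unknown function, and integrate by parts. The least energy in one mode, with scalar boundary values $A$ and $B$, is then
\begin{equation}\label{eq:mode}
\ell_\nu(\kappa)A^2-\ell_\nu(\kappa\e^2)B^2+\frac1{I_\nu}\Big(\frac{\e^\nu A}{\phi_\nu(\kappa)}-\frac B{\phi_\nu(\kappa\e^2)}\Big)^2,
\end{equation}
where $\ell_\nu(t)=\nu+2t\phi_\nu'(t)/\phi_\nu(t)$ and
\[
I_\nu=\e^{2\nu}\int_\e^1\frac{dr}{r^{1+2\nu}\phi_\nu(\kappa r^2)^2}=\sum_{j\ge0}b_{\nu,j}\kappa^j\,\frac{\e^{2j}-\e^{2\nu}}{2\nu-2j}.
\]
For $j=\nu$ the last fraction is to be read as $\e^{2\nu}\log(1/\e)$.

Let $\nu>0$. Put $l=\e\log(1/\e)$, so that the exceptional fraction is $\e^{2\nu-1}l$. Regard $\kappa$, $\e^{1/2}$ and $l$ as independent complex variables in the polydisc
\[
|\kappa|<2\kappa_0,\qquad|\e^{1/2}|<\tfrac23,\qquad|l|<1.
\]
This polydisc contains the closure of the set of their actual values. Since $\nu/|\nu-j|\le1+2j$ for $j\ne\nu$, we have
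\[
\big|2\nu I_\nu-(1-\e^{2\nu})\big|\le4\sum_{j\ge1}(1+2j)(2\kappa_0/t_0)^j.
\]
Also $|\e^{2\nu}|\le\frac49$, so $|2\nu I_\nu|\ge\frac12$ if $\kappa_0$ is small. Hence the coefficients of \eqref{eq:mode} are holomorphic on the polydisc and bounded by $C\nu$, uniformly in $\nu$. By Cauchy's estimates, their direct sum is holomorphic with values in the bounded forms on $\mathbf H_m\oplus\mathbf H_m$. For $\nu\ge1$ the same holds for the coefficient of $AB$ divided by $\e$.

For $\nu=0$, the difference $I_0-\log(1/\e)$ is holomorphic in $(\kappa,\e)$, and the integral formula gives $I_0\ge\frac49\log(1/\e)$. So the coefficients of \eqref{eq:mode} are bounded and definable, and the coefficient of $AB$ is $O(1/\log(1/\e))$.
\end{proof}

\subsection{The energy of a cluster: Proof of Theorem \ref{thm:KL}}
For a tuple $Z$ of $m$ distinct points of $\D$, with $m$ of either parity, define $\mathcal I_Z$ over $\D\setminus Z$ as before. For $A\in\mathbf H_m$ let
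\[
\Qcal_{\kappa,Z}(A)=\min\big\{E_\kappa(h;\D):h\in W^{1,2}(\D;\mathcal I_Z),\ h=A\text{ on }\pa\D\big\}.
\]
Traces are identified with elements of $\mathbf H_m$ only up to a global sign, which does not affect a quadratic form. Let $\mathcal X_m$ be the set of such tuples with $z_1=0$ and $\max|z_i|\le\frac18$.

\begin{lemma}[Clusters are tame]\label{l:cluster}
For every $m\ge1$, $\Qcal$ is tame on $[0,\kappa_0]\times\mathcal X_m$.
\end{lemma}

\begin{proof}
For $m=1$ the space of sections is fixed, and (T3) applies by \eqref{eq:small}. Let $m\ge2$ and assume the lemma for fewer points.

\medskip\noindent{\it Step 1 (clusters of unit size)}: We show that $\Qcal$ is tame on the set where $\kappa\le\kappa_0$, $z_1=0$ and $\max|z_i|=\frac12$. By compactness it suffices to work in a small box around a point $(\kappa^0,Z^0)$ of the closure of this set. Entries of $Z^0$ may coincide. Let $c^0_k$ be their distinct values and let $I_k=\{i:z^0_i=c^0_k\}$. There are at least two values, so $|I_k|<m$.

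Choose $t\in(0,1)$ such that the discs $\Mob_{\kappa^0,c^0_k}(t\overline\D)$ are disjoint and contained in $\D$. Let $\Pi$ be their complement in $\D$. For $(\kappa,Z)$ in the box, put $c_k=z_{\min I_k}$ and
\[
Z_k=\big(t^{-1}\Mob_{\kappa,c_k}^{-1}(z_i)\big)_{i\in I_k},\qquad\Theta=\mathrm{id}+\sum_k\beta_k\,\big(\Mob_{\kappa,c_k}\circ\Mob_{\kappa^0,c^0_k}^{-1}-\mathrm{id}\big).
\]
Here the $\beta_k$ are fixed cutoffs with disjoint supports in $\D$, and $\beta_k=1$ near the $k$-th disc. If the box is small, then $Z_k\in\mathcal X_{|I_k|}$, and $\Theta$ is a diffeomorphism of $\Pi$ onto $\D\setminus\bigcup_k\Mob_{\kappa,c_k}(t\overline\D)$. It depends analytically on $(\kappa,c)$ with values in $C^1$.

The pullback of $\mathcal I_Z$ to $\Pi$ is isomorphic, uniquely up to sign, to the fixed bundle $\mathcal I$ with monodromy $(-1)^{|I_k|}$ around the $k$-th hole. Minimizing first inside the holes, we find that $\Qcal_{\kappa,Z}(A)$ is the minimum of
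\begin{equation}\label{eq:thick}
E_\kappa\big(h\circ\Theta^{-1};\Theta(\Pi)\big)+\sum_k\Qcal_{t^2\kappa,Z_k}\Big(h\circ\Mob_{\kappa^0,c_k^0}(t\,\cdot)\big|_{\pa\D}\Big)
\end{equation}
among $h\in W^{1,2}(\Pi;\mathcal I)$ equal to $A$ on $\pa\D$. After a change of variables, the first term is analytic in $(\kappa,c)$. The other terms are tame by induction, since the trace maps do not depend on the parameters. By \eqref{eq:small}, the form \eqref{eq:thick} is uniformly coercive on sections vanishing on $\pa\D$. Now apply (T3).

\medskip\noindent{\it Step 2 (small clusters)}: For $Z\in\mathcal X_m$ put $\e=2\max|z_i|\in(0,\frac14]$. Then
\[
\Qcal_{\kappa,Z}(A)=\min_B\mathcal P(A,B),\qquad\mathcal P(A,B)=\Ncal_{\kappa,\e}(A,B)+\Qcal_{\e^2\kappa,Z/\e}(B).
\]
The form $\mathcal P$ is tame by Step 1 and Lemma \ref{l:neck}. Apply \eqref{eq:small} and keep only the Dirichlet energy of the annulus. This gives
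\[
\mathcal P(0,B)\ge c\|B_\perp\|^2_{\mathbf H_m}+\frac{c\,B_0^2}{\log(1/\e)}.
\]
If $m$ is odd, we conclude by (T3).

If $m$ is even, we first minimize over $B_\perp$. By (T3) the result is a tame form
\[
\mathcal P_1(A)+2B_0\,\mathcal L(A)+\gamma_1B_0^2,\qquad\gamma_1\ge\frac c{\log(1/\e)}.
\]
By \eqref{eq:cross} and the Schur complement formula, $\mathcal L(A)=\frac12\gamma A_0+\e\mathcal L_1(A)$ with $\mathcal L_1$ tame. The functions $\gamma/\sqrt{\gamma_1}$ and $\e/\sqrt{\gamma_1}$ are bounded and definable, so $\mathcal L/\sqrt{\gamma_1}$ is tame. Hence $\Qcal_{\kappa,Z}=\mathcal P_1-(\mathcal L/\sqrt{\gamma_1})^2$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KL}]
Fix an even $m\le m_0$ and $Z^0\in\mathcal Z^m$, possibly with repeated entries. Repeat Step 1 above with $\Sp$ in place of $\D$ and $\kappa=1$. Take $t^2\le\kappa_0$, with $t$ so small that the holes and the supports of the cutoffs avoid $O$. Trivialize the fixed bundle $\mathcal I$ over each $Q_j$. This is consistent with \eqref{eq:move}, since those diffeomorphisms are supported in the holes.

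For tuples $Z$ of distinct points in a small open box around $Z^0$, the number $f(Z,a)$ is the minimum over $h\in W^{1,2}(\Pi;\mathcal I)$ of \eqref{eq:thick} plus $\Lambda|\pi(h)-a|^2$. By Lemma \ref{l:cluster} this is a tame family of quadratic forms in $(h,a)$. By \eqref{eq:coercive} it is uniformly coercive on $\{a=0\}$. By (T3) and (T1), the coefficients of $f(Z,\cdot)$ are definable functions of $Z$. So $f$ is definable.

Apply Theorem \ref{thm:Ku} to $|f|$ on the bounded open set of pairs $(Z,a)$ with $Z$ as above, $|a|<R$ and $f\ne0$. Near $0$, the function $\Psi'$ is integrable, and it is monotone because it is definable. If it is non-increasing there, take $\psi=c/\Psi'$ near $0$. Otherwise it is bounded there, and we take $\psi$ constant. This proves the inequality for small $|f|$. For the remaining values, $2f=a\cdot\nabla_af$ gives $|\nabla f|\ge2|f|/R$, so it suffices to truncate $\psi$ at a small constant.

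Finally, cover each $\mathcal Z^m$ by finitely many boxes and take the minimum of the gauges.
\end{proof}

\section{Comparison with homogeneous maps}\label{s:comp}

\subsection{A penalized problem on the sphere}
Fix a cone $\Phi$ into $\T_q$ of degree $\alpha$. By Lemmas \ref{l:network} and \ref{l:discs} there is a coercive family in $\{|\Phi|>0\}$. Let $i(j)$ be the label of $\Phi$ on $Q_j$. For $W:\Sp\to\T$ and $a\in\R^M$ put
\[
\pi_j(W)=\int_{\Sp}\hat W_{i(j)}\chi_j,\qquad J_a(W)=E(|W|)+\Lambda|\pi(W)-a|^2,\qquad a_0=\pi(\Phi).
\]
In this subsection and the next, constants may depend on $\Phi$, $q$, $n$ and the discs.

\begin{lemma}[Comparison maps]\label{l:penal}
There are $\delta_1>0$ and a gauge $\psi_\Phi$ such that, if $|a-a_0|<\delta_1$, then $J_a$ has a minimizer $W$ in $W^{1,2}(\Sp;\T_q)$. With $w=|W|$ and $\xi=\Lambda(\pi(W)-a)$, the following hold.

\smallskip\noindent{\bf (i):} $W$ is Lipschitz, $w\le C$, the set $\{w=0\}$ is null, and $W_{i(j)}>0$ on $Q_j$. Moreover,
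\[
\Delta w+\lambda w=\sum_j\xi_j\chi_j\ \text{ in }\{w>0\},\qquad\Delta\hat W_i+\lambda\hat W_i\le0\ \text{ in }\Sp\setminus O\text{ for all }i\in\mathbb N.
\]

\noindent{\bf (ii):} If $J_a(W)\ne0$, then $|\xi|\ge\psi_\Phi(|J_a(W)|)$.
\end{lemma}

\begin{proof}
\noindent{\it Step 1 (existence)}: Let $W\in W^{1,2}(\Sp;\T_q)$ and $d=|W-\Phi|$. We have $E(|\Phi|)=0$ and $\Delta\hat\Phi_i+\lambda\hat\Phi_i\le0$. So \eqref{eq:dist} gives
\[
E(d)=E(|W|)+E(|\Phi|)-2\sum_i\int_{\Sp}e(\hat\Phi_i,W_i)\le E(|W|).
\]
Apply \eqref{eq:coercive} to the function equal to $\hat W_{i(j)}-|\Phi|$ on each $Q_j$ and to $d$ elsewhere. We obtain $J_{a_0}(W)\ge\frac12\|d\|^2_{W^{1,2}}$, and therefore
\[
J_a(W)\ge\tfrac12\|d\|^2_{W^{1,2}}-2\Lambda|a-a_0|\,\|d\|_{L^2}.
\]
Also $J_a(\Phi)=\Lambda|a-a_0|^2$. So a minimizer exists by the direct method. It is bounded in $W^{1,2}$ and satisfies $\|d\|_{L^2}\le C|a-a_0|$.

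\medskip\noindent{\it Step 2 (uniform closeness to $\Phi$)}: Let $D(t)$ be the Dirichlet energy of $W$ on a geodesic disc of radius $t\le1$. Let $\mathbf h$ be the componentwise harmonic extension of the boundary values of $W$. Inside the disc, replace $W$ by the map with components $(\mathbf h_i-\sum_{k\ne i}\mathbf h_k)_+$. This map takes values in $\T_q$, and its Dirichlet energy on the disc is at most $C\min\{D(t),tD'(t)\}$.

Both maps are bounded in $W^{1,2}(\Sp)$, and hence in $L^4$. So the other terms of $J_a$ change by at most $Ct$. Minimality gives $D(t)\le C_1tD'(t)+C_1t$ with $C_1\ge2$, and so $D(t)\le Ct^{1/C_1}$. By Morrey's lemma the minimizers are uniformly H\"older continuous. Thus $\|d\|_{L^\infty}\le\frac12\min_O|\Phi|$ if $\delta_1$ is small.

It follows that $W_{i(j)}>0$ on $Q_j$, and that $\{w=0\}$ lies in the compact set $\mathcal Z=\{|\Phi|\le\frac12\min_O|\Phi|\}$, which avoids $O$. The equation for $w$ is the Euler--Lagrange equation of $J_a$.

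\medskip\noindent{\it Step 3 (structure of $W$)}: Let $\rho^\alpha W^\rho(\omega)$ be a map into $\T_q$ that agrees with $\bar W$ outside a compact subset of the open cone over $\Sp\setminus O$ in $\R^3$. Integrating by parts in $\rho$, its Dirichlet energy exceeds that of $\bar W$ by
\[
\int_0^\infty\rho^{2\alpha}\Big(E(|W^\rho|)-E(w)+\big\|\rho\,\pa_\rho|W^\rho|\big\|^2_{L^2(\Sp)}\Big)\,d\rho.
\]
This is non-negative, because $\pi(W^\rho)=\pi(W)$. So $\bar W$ is energy-minimizing, and hence harmonic, in that cone. By Lemma \ref{l:network}, $\{w=0\}$ is an equiangular network with at most $m_0$ vertices, where $m_0$ does not depend on $a$. Near $O$, the equation shows that $w$ is $C^1$. This proves (i).

\medskip\noindent{\it Step 4 (the gradient inequality)}: Let $Z$ list the vertices of odd order. Changing the sign of $w$ across each nodal curve produces a section $h\in W^{1,2}(\mathcal I_Z)$ with $|h|=w$. Choose the trivializations so that $h=w$ on $O$. By (P3), $h$ solves $\Delta h+\lambda h=\sum_j\xi_j\chi_j$ outside a finite set. So $h$ is a critical point of $J_a$ in $W^{1,2}(\mathcal I_Z)$, and therefore
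\[
f(Z,a)=J_a(h)=J_a(W),\qquad\nabla_af(Z,a)=-2\xi.
\]
With $\Theta_{Z'}$ as in \eqref{eq:move}, we have
\[
f(Z',a)\le J_a(h\circ\Theta_{Z'}^{-1})=J_a(W\circ\Theta_{Z'}^{-1}),
\]
with equality at $Z'=Z$. Both sides are differentiable in $Z'$, so their gradients agree at $Z$. The right side has a minimum there. Hence $\nabla_Zf(Z,a)=0$, and (ii) follows from Theorem \ref{thm:KL}.
\end{proof}

\subsection{Linear estimates}
Fix a non-zero radial function $\zeta\in C_c^\infty(B_2\setminus\overline{B_1};[0,1])$ on $\R^{n+1}$, and put $c_0=\frac1{4\pi}\int\zeta^2\rho^{2\alpha}$. For $U:B_3\to\T$ let
\[
P(\rho,y)=\rho^{-\alpha}\pi\big(U(\rho\,\cdot,y)\big).
\]
Let $a(U)$ be the mean of $P$ over $\{\rho<2,\ |y|<2\}$ with respect to the measure $\rho^{2\alpha+2}d\rho\,dy$.

\begin{proposition}[Reduction to the sphere]\label{p:reduce}
There are $\delta_\Phi,C>0$ with the following property. Let $U:B_3\to\T$ be Lipschitz with $\|U-\bar\Phi\|_{L^\infty(B_3)}<\delta_\Phi$, and let $v=|U|$. Suppose that, for some $\tau\le1$,
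\begin{equation}\label{eq:hyp}
\Delta\hat U_i\le\tau^2\ \text{ for all }i,\qquad\|X\cdot\nabla v-\alpha v\|_{L^2(B_3)}+\|\nabla_yv\|_{L^2(B_3)}\le\tau.
\end{equation}
Then Lemma \ref{l:penal} applies with $a=a(U)$, and
\begin{equation}\label{eq:reduce}
|\xi|\le C\tau,\qquad\int\zeta^2e(v,v)\le c_0J_a(W)+C\tau^2.
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\it Step 1 (preliminaries)}: We have $|a-a_0|\le C\delta_\Phi$, so Lemma \ref{l:penal} applies if $\delta_\Phi$ is small. The first part of \eqref{eq:hyp} implies $|\Delta v|\le\tau^2$ in $\{v>0\}$.

Put $\Dcal A=(\rho\pa_\rho A-\alpha A,\ \rho\nabla_yA)$, so that $\|\Dcal v\|_{L^2(B_3)}\le C\tau$. For Lipschitz functions $A$ and $B$, an integration by parts in $\rho$ gives
\begin{equation}\label{eq:parts}
\int\nabla A\cdot\nabla(\zeta^2\rho^2B)=\int\zeta^2e(A,B)+\zeta^2\,\Dcal A\cdot\Dcal B+\zeta B\,\mathbf b\cdot\Dcal A,
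\end{equation}
where $\mathbf b=2(\zeta+\rho\pa_\rho\zeta,\ \rho\nabla_y\zeta)$ is bounded.

In the variables $(\log\rho,y)$, the measure defining $a$ is the product of an exponential law on a half-line and Lebesgue measure on a ball. Both factors satisfy a Poincar\'e inequality, and so does their product. Since $|\hat U_i|=v$, we obtain
\begin{equation}\label{eq:poinc}
\int\zeta^2\rho^{2\alpha}|P-a|^2\le C\int_{B_3}|\rho\pa_\rho v-\alpha v|^2+|\nabla_yv|^2\le C\tau^2.
\end{equation}

The open set $\{\bar w>0\}$ has full measure. Define $A$ on it by $A=\hat U_i$ where $\bar W_i>0$. Put $g=\bar w-A$ and $d=|U-\bar W|$. By \eqref{eq:dist}, $|A|=v$ and $|g|=d$. Since $\Dcal\bar w=0$, we have $|\Dcal d|=|\Dcal A|=|\Dcal v|$ almost everywhere.

\medskip\noindent{\it Step 2 (the distance from $U$ to $\bar W$)}: We claim that
\begin{equation}\label{eq:subh}
\Delta d\ge-\tau^2+\rho^{\alpha-2}\operatorname{sgn}(g)\sum_j\xi_j\chi_j\qquad\text{in }\{d>0,\ \rho>0\}.
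\end{equation}
There are three cases. Near a point where $\bar W_i>0$ and $g>0$, we have $d=\bar w-\hat U_i$. Near a point where $\bar w>0$ and $g<0$, we have $v>0$ and $d=v-\bar w$. Near a point where $\bar w=0$ and $U_i>0$, we have $\omega\notin O$ and $d=v-\rho^\alpha\hat W_i$. In each case \eqref{eq:subh} follows from \eqref{eq:hyp} and Lemma \ref{l:penal}(i).

Test \eqref{eq:subh} with $\zeta^2\rho^2(d-\e)_+$ and let $\e\to0$. The axis $\{\rho=0\}$ is removed by a cutoff, since it has codimension three and $d$ is Lipschitz. By \eqref{eq:parts},
\begin{equation}\label{eq:test}
\int\zeta^2\Big(e(d,d)+\rho^\alpha g\sum_j\xi_j\chi_j\Big)\le C\tau\|\zeta d\|_{L^2}.
\end{equation}
For fixed $(\rho,y)$ we have $\pi(g)=\rho^\alpha(\pi(W)-P)$, that is,
\begin{equation}\label{eq:xi}
\rho^\alpha\xi=\Lambda\pi(g)+\Lambda\rho^\alpha(P-a).
\end{equation}
So, by \eqref{eq:coercive}, the integral over $\Sp$ of the bracket in \eqref{eq:test} is
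\[
E(d)+\Lambda|\pi(g)|^2+\Lambda\rho^\alpha(P-a)\cdot\pi(g)\ge\|d\|^2_{L^2(\Sp)}-\Lambda\rho^\alpha|P-a|\,\|d\|_{L^2(\Sp)}.
\]
With \eqref{eq:poinc}, this gives $\|\zeta d\|_{L^2}\le C\tau$. Then \eqref{eq:xi} and \eqref{eq:poinc} give $|\xi|\le C\tau$.

\medskip\noindent{\it Step 3 (the energy)}: Test $\Delta\hat U_i\le\tau^2$ with $\zeta^2\rho^2\bar W_i$ and sum over $i\le q$. Also test $\Delta v\ge-\tau^2$ with $\zeta^2\rho^2(v-\e)_+$ and let $\e\to0$. By \eqref{eq:parts},
\[
\int\zeta^2e(A,\bar w)+\zeta\bar w\,\mathbf b\cdot\Dcal A\ge-C\tau^2,\qquad\int\zeta^2e(A,A)+\zeta A\,\mathbf b\cdot\Dcal A\le C\tau^2.
\]
Subtracting and using $\|\zeta d\|_{L^2}\le C\tau$, we get $-\int\zeta^2e(A,g)\le C\tau^2$. Almost everywhere,
\[
-2e(A,g)=e(v,v)-e(\bar w,\bar w)+e(g,g)\ge e(v,v)-e(\bar w,\bar w)-\lambda d^2.
\]
Hence $\int\zeta^2e(v,v)\le c_0E(w)+C\tau^2\le c_0J_a(W)+C\tau^2$.
\end{proof}

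\begin{corollary}[Discreteness of the frequencies]\label{c:discrete}
The set $\Acal$ has finitely many elements in each bounded interval.
\end{corollary}

\begin{proof}
Otherwise, by Lemma \ref{l:compact}(i), there are normalized cones $\Phi_k$ into $\T_q$, of degrees $\alpha_k\ne\alpha$, that converge to a cone $\Phi$ of degree $\alpha=\lim\alpha_k$. For large $k$, Proposition \ref{p:reduce} applies with $n=2$, $U=\rho^{\alpha_k}\Phi_k$ and $\tau=C|\alpha_k-\alpha|$.

Put $\lambda_k=\alpha_k(\alpha_k+1)$. Then $E(|\Phi_k|)=\lambda_k-\lambda$ and $a=(1+O(\tau))\pi(\Phi_k)$. So
\[
J_a(W)\le J_a(\Phi_k)\le\lambda_k-\lambda+C\tau^2.
\]
Since $\int\zeta^2e(v,v)=(c_0+O(\tau))(\lambda_k-\lambda)$, \eqref{eq:reduce} gives $J_a(W)\ge\lambda_k-\lambda-C\tau^2$. Thus $|J_a(W)|\ge c\tau$. Lemma \ref{l:penal}(ii) now gives $\psi_\Phi(c\tau)\le|\xi|\le C\tau$, which contradicts \eqref{eq:gauge} as $k\to\infty$.
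\end{proof}

\subsection{A gradient inequality for the frequency}\label{ss:freq}
Let $U$ be a segregated solution, let $v=|U|$, and let $K\subset\{v=0\}$ be a compact set on which $N_x(0^+)=\alpha$. By (P1) there are $C_0,\bar r>0$ such that
\[
s(x,r)=N_x(r)-\alpha+C_0r^2
\]
satisfies, for $x\in K$ and $r\le\bar r$,
\begin{equation}\label{eq:mono}
r\pa_rs(x,r)\ge\|r\pa_rv_{x,r}\|^2_{L^2(\pa B_1)}+r^2.
\end{equation}
In particular $s(x,r)\ge r^2/2$. By (P2) we may also assume that $v_{x,r}\le C$ on $B_4$ for $r\le\bar r/4$. For such $r$ put
\[
\tau(x,r)=\|X\cdot\nabla v_{x,r}-\alpha v_{x,r}\|_{L^2(B_4)}+r.
\]

\begin{proposition}[Gradient inequality for the frequency]\label{p:freq}
There is a gauge $\psi$ such that, for every $x\in K$, every $r\le\bar r/4$ and every linear subspace $L$ of dimension $n-2$,
\[
\psi\big(s(x,r)\big)\le\tau(x,r)+\|\nabla_Lv_{x,r}\|_{L^2(B_3)}.
\]
Here $\nabla_L$ is the component of the gradient along $L$.
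\end{proposition}

\begin{proof}
Denote the right side by $\tau$, write $s=s(x,r)$, and rotate so that $L=\{\rho=0\}$.

\medskip\noindent{\it Step 1 (choice of a cone)}: Take $q$ from Lemma \ref{l:compact}. The cones $\Phi$ into $\T_q$ of degree $\alpha$ with $\|\bar\Phi\|_{L^2(\pa B_1)}=1$ form a compact set. Cover it by finitely many of the open sets $\{\Phi:\|\bar\Phi-\bar\Phi_l\|_{L^\infty(B_3)}<\delta_{\Phi_l}\}$.

There is $\tau_0>0$ such that, if $\tau\le\tau_0$, then $\|U_{x,r}-\bar\Phi_l\|_{L^\infty(B_3)}<\delta_{\Phi_l}$ for some $l$, after a permutation of the labels. Indeed, along a sequence with $\tau\to0$ we have $r\to0$, and every limit of $v_{x,r}$ has the form $\rho^\alpha w(\omega)$ in $B_3$. So Lemma \ref{l:compact}(ii) applies.

The map $U_{x,r}$ satisfies \eqref{eq:hyp} with $C\tau$ in place of $\tau$, because $r\le\tau$. After decreasing $\tau_0$, we therefore have \eqref{eq:reduce} whenever $\tau\le\tau_0$.

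\medskip\noindent{\it Step 2 (a Pohozaev identity)}: In this step write $v$ for $v_{x,r}$ and put $Y=X\cdot\nabla v-\alpha v$. Let $\vartheta$ be the compactly supported radial function with $\nabla\vartheta=-\zeta^2X$. Use the field $T=\vartheta\cdot(\rho\omega,0)$ in the rescaled form of \eqref{eq:inner}. This gives
\begin{align*}
\int\vartheta\big(|\nabla v|^2+2|\nabla_yv|^2\big)&=\int\zeta^2\big(\rho^2|\nabla v|^2-2(\rho\pa_\rho v)(X\cdot\nabla v)\big)+O(r^2)\\
&=\int\zeta^2\big(|\nabla_\omega v|^2-\alpha^2v^2-2\alpha vY\big)+O(\tau^2).
\end{align*}
In the second line, the terms linear in $\rho\pa_\rho v-\alpha v$ have cancelled. Testing the equation for $v$ with $\vartheta(v-\e)_+$ and letting $\e\to0$ gives $\int\vartheta|\nabla v|^2=\int\zeta^2v(\alpha v+Y)+O(r^2)$. Therefore
\begin{equation}\label{eq:poho}
(2\alpha+1)\int\zeta^2vY=\int\zeta^2e(v,v)+O(\tau^2).
\end{equation}
On the other hand, by (P1) and the monotonicity of $s(x,\cdot)$,
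\begin{equation}\label{eq:lower}
\int\zeta^2vY=\int_1^2\zeta(t)^2\,t^n\,\frac{H_x(tr)}{H_x(r)}\big(\tilde N_x(tr)-\alpha\big)\,dt\ge cs-Cr^2.
\end{equation}

\medskip\noindent{\it Step 3 (conclusion)}: If $\tau\le\tau_0$, then \eqref{eq:reduce}, \eqref{eq:poho} and \eqref{eq:lower} give $s\le C_1(J_a(W)_++\tau^2)$. So either $s\le2C_1\tau^2$ or $J_a(W)\ge s/(2C_1)$. In the second case, Lemma \ref{l:penal}(ii) gives $\psi_{\Phi_l}(s/(2C_1))\le|\xi|\le C\tau$. In all cases, including $\tau>\tau_0$, we get $\psi(s)\le\tau$ for the gauge
\[
\psi(s)=c\min\Big\{1,\ \sqrt s,\ \min_l\psi_{\Phi_l}\big(s/(2C_1)\big)\Big\},
\]
with $c>0$ small.
\end{proof}

\section{Uniqueness of tangent functions: Proof of Theorem \ref{thm:seg}}\label{s:unique}

\subsection{Scales at which a measure spreads}
Let $n\ge3$ and let $\mu$ be a probability measure on a half-open cube in $\R^{n+1}$. Given an integer $b\ge4$, subdivide the cube repeatedly into $b^{n+1}$ equal \emph{children}. Let $R_k(x)$ be the cube of generation $k\ge0$ that contains $x$.

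Fix $C_n\ge1$ such that at most $C_nb^{n-3}$ children of a cube of side $\ell$ meet the $(\ell/b)$-neighborhood of any affine subspace of dimension at most $n-3$. A child $R'$ of $R$ is \emph{heavy} if $\mu(R')\ge b^{-2(n+1)}\mu(R)>0$. A cube is \emph{good} if it has more than $C_nb^{n-3}$ heavy children. Let $g_k(x)$ be the number of good cubes among $R_0(x),\dots,R_{k-1}(x)$.

\begin{lemma}[A positive proportion of cubes are good]\label{l:cubes}
For every $\delta\in(0,1)$ there are $b$ and $\theta>0$ with the following property. If $\mu(B_r(x))\le Cr^{n-3+\delta}$ for all $x$ and $r$, then there is a non-negative $\beta\in L^1(\mu)$ such that $g_k\ge\theta k-\beta$ for all $k$.
\end{lemma}

\begin{proof}
Put $A=2(C_nb^{n-3})^{1/2}$. If $R$ is not good, the sum of $\mu(R')^{1/2}$ over its children is at most $A\mu(R)^{1/2}$. Indeed, the Cauchy--Schwarz inequality handles the heavy children, and the others contribute at most $\mu(R)^{1/2}$. If $R$ is good, the sum is at most $b^{(n+1)/2}\mu(R)^{1/2}$. By induction,
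\[
\sum_{R\text{ of generation }k}\mu(R)^{1/2}\,b^{-(n+1)g_k(R)/2}\le A^k,
\]
where $g_k(R)$ is the constant value of $g_k$ on $R$. Let $\theta=\delta/(2n+2)$. Since $\mu(R)\le Cb^{-k(n-3+\delta)}$, we get
\[
\mu\{g_k\le\theta k\}\le Cb^{-k(n-3+\delta)/2}\,b^{(n+1)\theta k/2}A^k=C\big(2\sqrt{C_n}\,b^{-\delta/4}\big)^k.
\]
For large $b$ this is at most $C2^{-k}$. Take $\beta=\sum_kk\,\mathbf 1_{\{g_k\le\theta k\}}$.
\end{proof}

\subsection{Finite length of the curve of rescalings}

\begin{proposition}[Uniqueness almost everywhere]\label{p:unique}
Let $U$, $K$ and $\alpha$ be as in Section \ref{ss:freq}. If $n=2$, the tangent function is unique at every point of $K$. If $n\ge3$ and $\mu$ is a finite measure on $K$ with $\mu(B_r(x))\le Cr^{n-3+\delta}$ for some $\delta\in(0,1)$, the tangent function is unique at $\mu$-almost every point.
\end{proposition}

\begin{proof}
If $n=2$, put $b=4$ and $r_k=\bar r\,b^{-k-1}$. If $n\ge3$, take $b$ and $\theta$ from Lemma \ref{l:cubes}. By restricting and normalizing, we may then assume that $\mu$ is a probability measure on a cube of diameter $\bar r/b$. So $r_k=\bar r\,b^{-k-1}$ is the diameter of the cubes of generation $k$. With $\psi$ from Proposition \ref{p:freq}, define functions on $K$ by
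\[
s_k=s(\cdot,r_k),\qquad\sigma_k=(s_k-s_{k+1})^{1/2},\qquad\tau_k=\tau(\cdot,r_k),\qquad\psi_k=\psi(s_k).
\]
The first two are defined for $k\ge-1$, and we use the last two for $k\ge0$.

\medskip\noindent{\it Step 1 (a criterion for uniqueness)}: Since $\psi$ is non-decreasing,
\begin{equation}\label{eq:telescope}
\sum_{k\ge0}\frac{\sigma_k^2}{\psi_k}\le\int_0^{s_0}\frac{ds}{\psi(s)}\le C\qquad\text{on }K.
\end{equation}
Suppose that $\sum_k\psi_k(x)<\infty$. Then $\sum_k\sigma_k(x)<\infty$ by the Cauchy--Schwarz inequality. By \eqref{eq:mono},
\[
\int_0^{r_0}\|\pa_rv_{x,r}\|_{L^2(\pa B_1)}\,dr\le(\log b)^{1/2}\sum_{k\ge0}\sigma_k(x)<\infty.
\]
So $v_{x,r}$ converges in $L^2(\pa B_1)$. Tangent functions at $x$ are homogeneous of degree $\alpha$, so they all coincide. It remains to prove that $\sum_k\psi_k$ is finite.

\medskip\noindent{\it Step 2 (an upper bound at all scales)}: By (P1), \eqref{eq:mono} and $s\ge r^2/2$,
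\[
\|X\cdot\nabla v_{x,r}-\alpha v_{x,r}\|^2_{L^2(\pa B_1)}=\|r\pa_rv_{x,r}\|^2_{L^2(\pa B_1)}+(\tilde N_x(r)-\alpha)^2\le r\pa_rs+Cs^2.
\]
Integrate in polar coordinates, using $H_x(tr)\le CH_x(r)$ for $t\le4$ and $r_k\le C\sigma_k$. This gives
\[
\tau_k^2\le C\int_0^4t^n\big(r\pa_rs+s^2\big)(\cdot,tr_k)\,dt+2r_k^2\le C\sum_{j\ge k-1}4^{k-j}\sigma_j^2+Cs_{k-1}^2.
\]
Take square roots and sum. Since $\sigma_j$ and $s_j$ are bounded,
\[
\sum_{k=0}^m\tau_k\le C\sum_{k=0}^m(\sigma_k+s_k)+C.
\]

Let $\e>0$. We have $\sigma_k\le\e\psi_k+\sigma_k^2/(\e\psi_k)$. The continuous functions $s_k$ decrease to zero on $K$, and hence do so uniformly. By \eqref{eq:gauge}, $s_k\le\e\psi_k$ on $K$ for all large $k$. With \eqref{eq:telescope}, we obtain
\begin{equation}\label{eq:upper}
\sum_{k=0}^m\tau_k\le C\e\sum_{k=0}^m\psi_k+C_\e\qquad\text{on }K,
\end{equation}
where $C$ is independent of $\e$ and both constants are independent of $m$.

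If $n=2$, Proposition \ref{p:freq} says that $\psi_k\le\tau_k$. Taking $\e$ small in \eqref{eq:upper} completes the proof in this case.

\medskip\noindent{\it Step 3 (a lower bound at good scales)}: Let $n\ge3$. Let $x,x'\in K$ with $|x-x'|\le r_k$, and put $p=(x'-x)/r_k$. Then $v_{x,r_k}(X)$ is a multiple of $v_{x',r_k}(X-p)$, with the bounded factor $\|v_{x,r_k}\|_{L^2(\pa B_1(p))}$. Writing $p=X-(X-p)$, we get
\begin{equation}\label{eq:split}
\|p\cdot\nabla v_{x,r_k}\|_{L^2(B_3)}\le\tau_k(x)+C\tau_k(x').
\end{equation}

Suppose that $R=R_k(x)$ is good. Each heavy child contains a point of $K$ at which
\[
\tau_k\le\frac{b^{2(n+1)}}{\mu(R)}\int_R\tau_k\,d\mu.
\]
By the choice of $C_n$, we can select such points $x_1,\dots,x_{n-2}$ one at a time so that $x_i$ has distance at least $cr_k/b$ from the affine span of $x,x_1,\dots,x_{i-1}$. Apply Proposition \ref{p:freq} with $L$ spanned by the vectors $x_i-x$. By \eqref{eq:split},
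\[
\psi_k(x)\le C\tau_k(x)+\frac C{\mu(R)}\int_R\tau_k\,d\mu.
\]
The function $g_{k+1}-g_k$ is the indicator of the union of the good cubes of generation $k$. Hence
\begin{equation}\label{eq:good}
\int(g_{k+1}-g_k)\,\psi_k\,d\mu\le C\int\tau_k\,d\mu.
\end{equation}

\medskip\noindent{\it Step 4 (from good scales to all scales)}: The sequence $\psi_k$ is non-increasing and bounded by $1$. Summation by parts and Lemma \ref{l:cubes} give
\[
\sum_{k=0}^m(g_{k+1}-g_k)\psi_k=\sum_{k=1}^mg_k(\psi_{k-1}-\psi_k)+g_{m+1}\psi_m\ge\theta\sum_{k=0}^m\psi_k-\beta.
\]
Integrate, and use \eqref{eq:good} and \eqref{eq:upper}. We find
\[
\theta\sum_{k=0}^m\int\psi_k\,d\mu\le C\e\sum_{k=0}^m\int\psi_k\,d\mu+C_\e+\int\beta\,d\mu.
\]
Choose $\e$ with $C\e\le\theta/2$ and let $m\to\infty$. Then $\sum_k\psi_k<\infty$ at $\mu$-almost every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seg}]
The claim about $\Acal$ is Corollary \ref{c:discrete}. Let $\Sigma'$ be the set of points of $\Gamma$ at which every tangent function has a spine of dimension at most $n-3$. It is empty if $n=2$. If $n\ge3$, then $\dim_{\mathcal H}\Sigma'\le n-3$ by Almgren's stratification argument \cite[Section 3.4]{Si96}, which uses only (P2). By Lemma \ref{l:compact}(ii), the frequency belongs to $\Acal$ at every point of $\Gamma\setminus\Sigma'$.

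For $\alpha\in\Acal$, let $\Sigma^\alpha$ be the set of points of $\Gamma$ with frequency $\alpha$ and more than one tangent function. It is a Borel set, because $(x,r)\mapsto v_{x,r}$ is continuous and the frequency is upper semicontinuous. If $n=2$, it is empty by Proposition \ref{p:unique}, applied with $K$ a single point. Suppose that $n\ge3$ and $\dim_{\mathcal H}\Sigma^\alpha>n-3$. Frostman's lemma \cite[Theorem 8.8]{Ma} then gives a non-zero measure on a compact subset of $\Sigma^\alpha$ to which Proposition \ref{p:unique} applies. This is a contradiction.

Since $\Acal$ is countable, $\Sigma=\Sigma'\cup\bigcup_{\alpha\in\Acal}\Sigma^\alpha$ has the required size. By (P3), $\Sigma\subset\Scal$. For $x\in\Gamma\setminus\Sigma$ the rescalings converge to the unique tangent function $\varphi_x$, by (P2). Part (ii) follows from Lemmas \ref{l:compact}(ii) and \ref{l:network}.

Limits of zeros of $v_{x,r}$ are zeros of $\varphi_x$. Conversely, suppose that a ball centered at a zero of $\varphi_x$ contains no zero of $v_{x,r_k}$, for some $r_k\to0$. Then $\varphi_x$ is harmonic in that ball, so it vanishes there by the maximum principle. This contradicts (P3), and (i) follows.

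For (iii), let $\Scal_j$ be the set of $x\in\Scal\setminus\Sigma$ at which the spine $L_x$ of $\varphi_x$ has dimension $j$. By (P3) only $j=n-1$ and $j=n-2$ occur, and the tangent cone has the stated form when $j=n-1$. Let $S$ be the set of points of $\Scal_j$ with a given frequency $\alpha\in\Acal$. If $x\in S$ and $x_k\to x$ in $S\setminus\{x\}$, blow up at $x$ at the scales $|x_k-x|$. By (P2) and uniqueness,
\[
\operatorname{dist}(x_k-x,L_x)=o(|x_k-x|).
\]
So $S$ is a countable union of sets on each of which $\operatorname{dist}(x'-x,L)\le\frac12|x'-x|$ for all $x,x'$ and for one fixed $j$-dimensional subspace $L$. Each such set lies in a Lipschitz graph over $L$.
\end{proof}

\section{Minimizers: Proofs of Theorems \ref{thm:main} and \ref{thm:trees}}\label{s:min}

Let $u$, $\Omega'$ and $\Gamma$ be as in Theorem \ref{thm:main}. By \cite[Theorem 1.1 and Corollary 4.7]{NRS}, $v=1-u$ is a stationary solution in $\Omega'$. It remains to label the components of $\{v>0\}$.

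\begin{lemma}[The free boundary separates]\label{l:sides}
Let $B$ be an open ball with closure in $\Omega'$, and let $x\in\Rcal\cap B$. Then the two sides of $\Rcal$ at $x$ lie in different components of $B\setminus\Gamma$.
\end{lemma}

\begin{proof}
Suppose not. Then for all small $t$ the set $B_{2t}(x)\setminus\Gamma$ lies in a single component $D$ of $B\setminus\Gamma$.

We claim that $\{u=1\}\setminus B_t(x)$ is $\mathcal C$-spanning. Suppose that $\gamma\in\mathcal C$ misses this set. Since $\gamma$ is not contractible, it is not contained in $B_{2t}(x)$. So $\gamma\cap\overline{B_t(x)}$ is covered by finitely many disjoint subarcs that lie in $B_{2t}(x)$ and have endpoints outside $\overline{B_t(x)}$. These endpoints are not in $\Gamma$, so they are in $D$. Replace each subarc by a path in $D$ with the same endpoints. The new loop misses $\{u=1\}$, and it is homotopic to $\gamma$ because $B$ is simply connected. Since $n+1\ge3$, a small perturbation makes it smooth and embedded. It then belongs to $\mathcal C$, which is a contradiction.

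Let $\eta\in C^\infty_c(B_t(x);[0,1])$ equal $1$ on $B_{t/2}(x)$. By the claim, $u-\e\eta$ is admissible in \eqref{eq:problem} for small $t$ and $\e>0$. If the volume constraint is present, we restore it by composing with a diffeomorphism, isotopic to the identity and supported in a fixed ball away from $x$. By \cite[Lemma A.1]{NRS}, this costs at most $C\e\int\eta$ in energy, with $C$ independent of $t$. By minimality, letting $\e\to0$ and using (P3), we get
\[
0\le2\int\nabla v\cdot\nabla\eta+C\int\eta\le-4\int_\Rcal|\nabla\tilde v|\,\eta\,d\mathcal H^n+C\int\eta\le-ct^n+Ct^{n+1}.
\]
This is false for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B$ be an open ball with closure in $\Omega'$, and let $D_1,D_2,\dots$ be the components of $B\setminus\Gamma$. The map $U=\sum_iv\,\mathbf 1_{D_i}\mathbf e_i$ is Lipschitz from $B$ into $\T$. We check that $\Delta\hat U_i\le k_Gv$.

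In $\{v>0\}$ this holds because locally $\hat U_i=\pm v$. Near a point of $\Rcal$, Lemma \ref{l:sides} shows that $D_i$ occupies at most one side. If it occupies one side, then $\hat U_i=\pm\tilde v$ and (P3) applies. If it occupies neither, then $\hat U_i=-v$ and we use $2\Delta v\ge G'(v)$. So the inequality holds in $B\setminus\Scal$.

The set $\Scal$ is closed and $\mathcal H^n(\Scal)=0$. Hence there are cutoffs that vanish near $\Scal\cap\overline B$ and converge to $1$ in $W^{1,1}(B)$. Since $\hat U_i$ is Lipschitz, the inequality extends to $B$.

Thus $U$ is a segregated solution in $B$, and Theorem \ref{thm:seg} applies. We conclude by covering $\Omega'$ with countably many such balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
The map $U$ is a segregated solution, so Theorem \ref{thm:seg} applies. Let $x\in\Gamma\setminus\Sigma$. Every subsequential limit of $U_{x,r}$ is a continuous map into $\T_q$ with modulus $\varphi_x$. Since $\{\varphi_x>0\}$ has finitely many components, there are finitely many such maps. The set of limits is connected, because the curve $r\mapsto U_{x,r}$ is continuous and precompact. So it consists of a single map.
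\end{proof}

\end{document}
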